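\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Y}{\mathbb Y}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\ZZ}{\mathfrak Z}
\newcommand{\Ups}{\Upsilon}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\ind}{\mathbf 1}

\begin{document}

\title{The sharp phase transition for the $\Phi^3_3$-measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact range of parameters in which the $\Phi^3_3$-measure on the three-dimensional torus, with coupling constant $\sigma$ and taming $A|\int :\!u^2\!:dx|^\gamma$, is normalizable. Oh, Okamoto, and Tolomeo treated very small and very large $|\sigma|$, and asked whether there is a threshold and what happens there. For $\gamma=3$ and every $A>0$, we prove that the measure is normalizable if and only if
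\[
\sigma^2\le \frac{\|Q\|_{L^2(\R^3)}^2}{(2\pi)^3\big(2\pi^2+(6A)^{-1/2}\big)},
\]
where $Q$ is the ground state of $-\Delta Q+Q=Q^2$. In particular, it is normalizable at the threshold, in contrast with the two-dimensional model. For $\gamma>3$ the threshold is the value at $A=\infty$ and is not attained. For $\gamma<3$ the measure is never normalizable. We also show that, for $\gamma=3$ and above the threshold, the truncated measures converge to the Dirac mass at zero in $H^{-s}$ for every $s>\frac12$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

Let $\T^3=(\R/2\pi\Z)^3$ carry the normalized Lebesgue measure, and let $\mu$ be the Gaussian free field with covariance $(1-\Delta)^{-1}$. This paper concerns the $\Phi^3_3$-measure, whose formal expression is
\begin{equation}\label{formal}
d\rho(u)=Z^{-1}\exp\bigg(\frac\sigma3\int_{\T^3}:\!u^3\!:dx-A\bigg|\int_{\T^3}:\!u^2\!:dx\bigg|^\gamma\bigg)d\mu(u),
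\end{equation}
with $\sigma\neq0$ and $A,\gamma>0$. The cubic term is unbounded from above. The question is whether the second term keeps the total mass finite.

Questions of this kind go back to Lebowitz, Rose, and Speer \cite{LRS} and Bourgain \cite{Bo} in one dimension. There, the $L^2$-critical model has a threshold given by the mass of a ground state, and Oh, Sosoe, and Tolomeo \cite{OST} proved normalizability at the threshold. In two dimensions, Brydges and Slade \cite{BS} showed that the focusing quartic model is not normalizable. For the two-dimensional analogue of \eqref{formal} with $\gamma=2$, Barashkov, Seong, and Sosoe \cite{BSS} found the critical value of $A$ and proved that the measure is \emph{not} normalizable at this value.

The three-dimensional model was studied by Oh, Okamoto, and Tolomeo \cite{OOT}. Their main result on the measure \cite[Theorems 1.1 and 1.8]{OOT} provides unspecified constants $\sigma_1\ge\sigma_0>0$ with the following properties. If $\gamma=3$, $0<|\sigma|<\sigma_0$, and $A$ is large, then $\rho$ exists and is singular with respect to $\mu$. If $\gamma\ge3$ and $|\sigma|>\sigma_1$, then it is not normalizable. Related transitions between weak and strong coupling appear in \cite{OOT2,GOTT,Ni}. In \cite[Remark 1.12]{OOT}, the authors ask for a threshold separating the two regimes and for the behavior at the threshold. To the best of our knowledge, both questions have remained open. We answer them for all values of the parameters.

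Let $Q$ be the positive radial solution in $H^1(\R^3)$ of $-\Delta Q+Q=Q^2$, and set
\begin{equation}\label{thr}
M=\frac{\|Q\|^2_{L^2(\R^3)}}{(2\pi)^3},\qquad
\sigma_*(A)=\bigg(\frac{M}{2\pi^2+(6A)^{-1/2}}\bigg)^{\frac12},\qquad
\sigma_\infty=\bigg(\frac M{2\pi^2}\bigg)^{\frac12}.
\end{equation}
Here is an informal version of our result. The precise version is Theorem \ref{THM:main}.

\begin{theorem}\label{THM:0}
The $\Phi^3_3$-measure \eqref{formal} is normalizable if and only if
\begin{equation}\label{weak}
\gamma=3\ \text{ and }\ |\sigma|\le\sigma_*(A),\qquad\text{or}\qquad \gamma>3\ \text{ and }\ |\sigma|<\sigma_\infty .
\end{equation}
If $\gamma=3$ and $|\sigma|>\sigma_*(A)$, then the truncated $\Phi^3_3$-measures converge to the Dirac mass $\delta_0$ in $H^{-s}(\T^3)$ for every $s>\frac12$.
\end{theorem}

The last assertion identifies a limit that was mentioned as a possibility in \cite[Remark 1.10]{OOT}. The case $\gamma<3$ confirms an expectation stated in the same paper, and does so for every $\sigma\ne0$.

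\subsection{The phase diagram of the $\Phi^3_3$-measure}

We use the regularization of \cite{OOT}. Let $\Lambda_N=\Z^3\cap[-N,N]^3$, let $\pi_N$ be the Fourier projection onto $\Lambda_N$, and write $u_N=\pi_Nu$ and $\jb n^2=1+|n|^2$. With $v_N=\sum_{n\in\Lambda_N}\jb n^{-2}\sim N$, put
\[
X_N(u)=\int_{\T^3}(u_N^2-v_N)\,dx,\qquad V_N(u)=\frac13\int_{\T^3}(u_N^3-3v_Nu_N)\,dx .
\]
The renormalized potential energy is $R_N=-\sigma V_N+A|X_N|^\gamma+\alpha_N$, where
\begin{equation}\label{alpha}
\alpha_N=\frac{\sigma^2}3\sum_{\substack{n_1,n_2,n_3\in\Lambda_N\\ n_1+n_2+n_3=0}}\ \prod_{j=1}^3\jb{n_j}^{-2}\sim\log (2N).
\end{equation}
The partition function and the truncated measure are
\[
Z_N=\int e^{-R_N}d\mu,\qquad d\rho_N=Z_N^{-1}e^{-R_N}d\mu .
\]
The latter is defined when $Z_N<\infty$, which is always the case for $\gamma>\frac32$.

The density $e^{-R_N}$ has no limit, so normalizability has to be formulated through a $\sigma$-finite measure, as in \cite{OOT}. Let $\A$ be the closure of $C^\infty(\T^3)$ in the norm
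\[
\|u\|_\A=\sup_{0<t\le1}t^{\frac38}\|e^{t\Delta}u\|_{L^3},
\]
which is equivalent to the $B^{-3/4}_{3,\infty}$-norm. For $\delta>0$, define
\begin{equation}\label{nu}
\nu_{N,\delta}=(\pi_N)_\#\big(e^{-\delta\|u_N\|_\A^{20}-R_N}\mu\big),\qquad Z_{N,\delta}=\nu_{N,\delta}(\A).
\end{equation}
Proposition \ref{PROP:bar} below gives, for all values of the parameters, a nonzero $\sigma$-finite measure $\bar\rho$ on $\A$ such that $\nu_{N,\delta}\to e^{-\delta\|u\|_\A^{20}}\bar\rho$ for every $\delta>0$. For $\gamma\ge3$, it is a constant multiple of the measure $\bar\rho_\delta$ in \cite[Theorem 1.8]{OOT}. We write $\C^s=B^s_{\infty,\infty}(\T^3)$.

\begin{theorem}\label{THM:main}
Let $\sigma\ne0$ and $A,\gamma>0$.
\begin{itemize}
\item[(i)] \textup{(weakly nonlinear regime).} Suppose that \eqref{weak} holds. Then $Z_N\to\bar\rho(\A)\in(0,\infty)$, and $\rho_N$ converges weakly to $\rho=\bar\rho/\bar\rho(\A)$ on $\C^{-\frac12-\eps}$ for every $\eps>0$. The measures $\rho$ and $\mu$ are mutually singular.

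\item[(ii)] \textup{(strongly nonlinear regime).} Suppose that \eqref{weak} fails. Then $\bar\rho(\A)=\infty$ and $Z_N\to\infty$. If $\gamma>\frac32$, then $\rho_N(\|u\|_\A\le r)\to0$ for every $r>0$. In particular, no subsequence of $\{\rho_N\}$ converges weakly on $B^{-3/4}_{3,\infty}$.

\item[(iii)] \textup{(collapse).} Suppose that $\gamma=3$ and $|\sigma|>\sigma_*(A)$, and let $\frac12<s<\frac32$. There are $c,C>0$ such that, for all large $N$,
\[
cN^3\le\log Z_N\le CN^3,\qquad \int\|u\|_{H^{-s}}^2\,d\rho_N(u)\le CN^{1-2s}.
\]
\end{itemize}
\end{theorem}

Let us explain where \eqref{thr} comes from when $\gamma=3$. The dangerous configurations consist of a soliton $\sigma^{-1}\omega^2Q(\omega x)$, with $\omega\gg1$, on top of a free field of mass $\omega$. Raising the mass of the field lowers its Wick-ordered $L^2$-norm, and this hides most of the soliton from the taming. We will show that the logarithm of the weight of such configurations is at most
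\begin{equation}\label{expo}
\bigg(\frac{2\pi^2}3+\frac1{3\sqrt{6A}}-\frac M{3\sigma^2}\bigg)\omega^3-\frac\kappa2\,\omega^2+O(\omega^{\frac74}),
\end{equation}
where
\begin{equation}\label{kappa}
\kappa=2\pi^2-\pi\sum_{k\in\Z^3\setminus\{0\}}\frac{e^{-2\pi|k|}}{|k|}>0 .
\end{equation}
The three terms of order $\omega^3$ come from a Gaussian determinant, the Legendre transform of the taming, and the action of the soliton. Their sum vanishes exactly when $|\sigma|=\sigma_*(A)$. The critical case is then decided by the sign of $\kappa$.

The main difficulty is to prove \eqref{expo} with an error that is $o(\omega^2)$, uniformly in $N$. The correct mass $\omega$ depends on the configuration. It cannot be read off from $V_N$, whose fluctuations diverge with $N$. We read it off instead from a maximal function $T_N$ of the Wick cubes at all scales; see \eqref{T}. On each level set of $T_N$, we change the mass of the free field and apply the variational formula for the new mass. The problem then reduces to the sharp Sobolev inequality, and no expansion around the soliton manifold is needed.

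\begin{remark}
We use the variational method of Barashkov and Gubinelli \cite{BG} in the form developed in \cite{OOT}. The change of drift in Lemma \ref{LEM:ren} and the taming by the $\A$-norm are taken from \cite{OOT}. So are the arguments for convergence and singularity in Subsection \ref{SUB:bar}; see also \cite{BG2}. We include them because we need them for all parameters.

Linearizing an $L^2$-constraint by a change of mass is classical for the spherical model \cite{BK}. The picture of a soliton coexisting with a massive free field appears for the discrete nonlinear Schr\"odinger equation in \cite{DKK,KR}, following \cite{CK}. A collapse to $\delta_0$ was found by Rider \cite{Ri} in a one-dimensional infinite-volume limit; see also \cite{TW}. Divergence rates for other focusing models were obtained in \cite{GLLOW}.
\end{remark}

\begin{remark}
The paper \cite{OOT} also constructs an invariant hyperbolic dynamics for small $|\sigma|$. We do not treat the dynamics here.
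\end{remark}

\section{Notations and basic lemmas}

By the symmetry $u\mapsto-u$, we assume that $\sigma>0$. We fix an arbitrary $0<\eps\le\frac1{200}$ and write
\[
\|f\|_*=\|f\|_{\C^{-\frac12-\eps}},\qquad s_0=\tfrac12+2\eps,\qquad \|f\|_{H^1_\omega}^2=\|\nabla f\|_{L^2}^2+\omega^2\|f\|_{L^2}^2\quad(\omega\ge1).
\]
Constants may depend on $\sigma,A,\gamma,\eps$. They never depend on $\omega$, on a frequency cutoff, or on a drift, unless we say so. Integrals without a domain or measure are over $\T^3$. We denote by $E_N$ the space of real trigonometric polynomials with frequencies in $\Lambda_N$. Recall that $\pi_N$ is bounded on $L^3$ uniformly in $N$.

\subsection{Sobolev and Besov spaces}

We use the standard embeddings (see \cite{BCD})
\begin{equation}\label{emb}
\|f\|_\A\les\|f\|_*\les\|f\|_{H^{1-\eps}},\qquad \|f\|_\A\les\|f\|_{L^2},\qquad\|f\|_{L^3}\les\|f\|_{H^{\frac12}}.
\end{equation}
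The embedding $\C^{-\frac12-\eps}\subset\A$ is compact. Duality and the fractional Leibniz rule give
\begin{equation}\label{tri}
\bigg|\int yfg\bigg|\les\|y\|_*\big(\|f\|_{L^2}\|g\|_{H^{s_0}}+\|f\|_{H^{s_0}}\|g\|_{L^2}\big).
\end{equation}
Writing $f=e^{t\Delta}f+(1-e^{t\Delta})f$, we have $\|f\|_{L^3}\les t^{-3/8}\|f\|_\A+t^{1/4}\|f\|_{H^1}$ for $0<t\le1$. Optimizing in $t$ yields
\begin{equation}\label{int}
\|f\|_{L^3}\les\|f\|_\A^{\frac25}\|f\|_{H^1}^{\frac35}.
\end{equation}

The ground state $Q$ is unique, it decays exponentially together with its derivatives, and it minimizes $\|f\|_{H^1(\R^3)}^2/\|f\|_{L^3(\R^3)}^2$; see \cite{We,Kw}. The equation and the Pohozaev identity give
\begin{equation}\label{poh}
\int_{\R^3}|\nabla Q|^2=\int_{\R^3}Q^2=\frac12\int_{\R^3}Q^3=(2\pi)^3M .
\end{equation}

\begin{lemma}\label{LEM:sob}
For all $\omega\ge1$ and $f\in H^1(\T^3)$,
\[
(2M)^{\frac13}\omega\|f\|_{L^3}^2\le(1+C\omega^{-2})\|f\|_{H^1_\omega}^2 .
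\]
\end{lemma}

\begin{proof}
By the minimizing property, \eqref{poh}, and scaling,
\[
2\pi(2M)^{\frac13}\omega\|f\|^2_{L^3(\R^3)}\le\|\nabla f\|^2_{L^2(\R^3)}+\omega^2\|f\|^2_{L^2(\R^3)}.
\]
After normalizing the measure, this is the claim with $C=0$ for functions supported in a unit ball of $\T^3$. Choose finitely many smooth functions $\chi_j$, each supported in such a ball, with $\sum_j\chi_j^2=1$. The triangle inequality in $L^{3/2}$ gives $\|f\|_{L^3}^2\le\sum_j\|\chi_jf\|_{L^3}^2$. We conclude by the IMS localization formula
\[
\sum_j\|\chi_jf\|_{H^1_\omega}^2=\|f\|_{H^1_\omega}^2+\int f^2\sum_j|\nabla\chi_j|^2 .\qedhere
\]
\end{proof}

\subsection{Changing the mass}

Given $\omega\ge1$, set $\lambda=\omega^2-1$ and $c_\omega(n)=(\omega^2+|n|^2)^{-1}$. Let $\mu^\omega$ be the centered Gaussian measure with covariance $(\omega^2-\Delta)^{-1}$. Define
\[
m_N=\sum_{n\in\Lambda_N}\big(c_1(n)-c_\omega(n)\big),\qquad
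D_N=\frac12\sum_{n\in\Lambda_N}\bigg[\frac\lambda{\jb n^2}-\log\Big(1+\frac\lambda{\jb n^2}\Big)\bigg],
\]
and let $m$ and $D$ be the same sums over $\Z^3$. Let $\alpha_N^\omega$ be the sum \eqref{alpha} with $c_\omega(n_j)$ in place of $\jb{n_j}^{-2}$. A finite-dimensional Gaussian computation shows that, for measurable $f\ge0$,
\begin{equation}\label{mass}
\int f(u_N)\,e^{-\frac\lambda2X_N}d\mu=e^{D_N}\int f(u_N)\,d\mu^\omega .
\end{equation}

\begin{lemma}\label{LEM:mass}
With $\kappa>0$ as in \eqref{kappa}, we have
\[
m=2\pi^2\omega+O(1),\qquad D=\frac{2\pi^2}3\omega^3-\frac\kappa2\omega^2+O(1).
\]
Moreover, $0\le m-m_N\les\omega^2/N$, $\ 0\le D-D_N\les\omega^4/N$, and $0\le\alpha_N-\alpha_N^\omega\les\omega$.
\end{lemma}

\begin{proof}
The function $c_1-c_\omega$ on $\R^3$ is $O(|\xi|^{-4})$ at infinity, and
\[
\int_{\R^3}(c_1-c_\omega)(\xi)e^{i\xi\cdot x}d\xi=2\pi^2\,\frac{e^{-|x|}-e^{-\omega|x|}}{|x|}.
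\]
The right-hand side equals $2\pi^2(\omega-1)$ at $x=0$. By Poisson summation,
\[
m=2\pi^2\omega-\kappa-\pi\sum_{k\ne0}\frac{e^{-2\pi\omega|k|}}{|k|}.
\]
The expansion of $D$ follows, since $\partial_\omega D=\omega m$ and $D=0$ at $\omega=1$. The sum in \eqref{kappa} is at most $\sum_{j\ge1}(24j^2+2)e^{-2\pi j}<1$, so $\kappa>0$.

The summands of $m$ and $D$ are nonnegative and are bounded by $\lambda\jb n^{-4}$ and $\lambda^2\jb n^{-4}$, respectively. This gives the two truncation estimates. Finally, replacing one factor at a time and using Cauchy--Schwarz, we get $\alpha_N-\alpha_N^\omega\le\sigma^2m\sum_n\jb n^{-4}\les\omega$.
\end{proof}

\subsection{Tools from stochastic analysis}

Let $W$ be a cylindrical Wiener process on $L^2(\T^3)$ and let $Y(t)=(\omega^2-\Delta)^{-1/2}W(t)$, so that $Y(1)$ has law $\mu^\omega$. Put $Y_L(t)=\pi_LY(t)$. For $k=2,3$, let $\Y_L^k(t)$ be the $k$th Wick power of $Y_L(t)$ with respect to its own variance $t(v_L-m_L)$. Define
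\[
\ZZ_N(t)=\int_0^t(\omega^2-\Delta)^{-1}\pi_N\Y_N^2(t')\,dt' .
\]
A process written without its time variable is evaluated at $t=1$. Set
\[
B=B_N=1+\|\ZZ_N\|_{H^{1-\eps}}+\bigg|\int\Y_N^2\bigg|+\sup_{L\ge1}\bigg(\|Y_L\|_*+L^{-\eps}\|\Y_L^2\|_{H^{-1}}+L^{-\eps}\bigg|\int\Y_L^3\bigg|\bigg).
\]

\begin{lemma}\label{LEM:B}
For every finite $p\ge 1$, $\E[B^p]$ is bounded uniformly in $N$ and $\omega$. For $\omega=1$, the quantity
\[
d_{N,L}=\|Y_N-Y_L\|_*+\|\ZZ_N-\ZZ_L\|_{H^{1-\eps}}+\bigg|\int(\Y_N^2-\Y_L^2)\bigg|
\]
tends to $0$ in $L^p$ as $L\to\infty$, uniformly in $N\ge L$. Moreover, for $L\le N$ and every $\omega\ge1$,
\begin{equation}\label{ZZ}
\frac{\sigma^2}2\,\E\int_0^1\jb{\dot\ZZ_L,\dot\ZZ_N}_{H^1_\omega}dt=\alpha_L^\omega .
\end{equation}
\end{lemma}

\begin{proof}
By Wick's theorem, for $L\le N$,
\[
\E\Big[\widehat{\Y_L^2}(t,n)\overline{\widehat{\Y_N^2}(t,n)}\Big]=2t^2\sum_{\substack{n_1,n_2\in\Lambda_L\\ n_1+n_2=n}}c_\omega(n_1)c_\omega(n_2)\les\jb n^{-1},
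\]
where we used $c_\omega\le c_1$. This gives \eqref{ZZ}. It also bounds the second moments of $\|\ZZ_N\|_{H^{1-\eps}}$ and $\int\Y_N^2$ and, by dominated convergence, shows that these objects are Cauchy in $L^2$. Similarly, the second moments of $\|\Y_L^2\|_{H^{-1}}$ and $\int\Y_L^3$ are $O(\log(2L))$.

Gaussian hypercontractivity turns these into bounds on all moments. Combined with the embedding $W^{-\frac12-\frac34\eps,r}\subset\C^{-\frac12-\eps}$ for large $r$, it also gives $\E\|Y\|_*^p\les_p1$ and $\E\|Y-Y_L\|_*^p\les_p L^{-p\eps/2}$. To handle the supremum over $L$, we bound its $p$th power by the sum over $L$, which converges for large $p$.
\end{proof}

Let $\D_N$ be the class of processes $\Theta(t)=\int_0^t\dot\Theta\,dt'$ such that $\dot\Theta$ is $E_N$-valued and progressively measurable for the filtration of $W$, and
\[
\E\big[I(\Theta)+\|\Theta(1)\|_{L^2}^3\big]<\infty,\qquad\text{where}\quad I(\Theta)=\frac12\int_0^1\|\dot\Theta(t)\|_{H^1_\omega}^2dt .
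\]
We use the following case of the Bou\'e--Dupuis formula; see \cite{BD}, \cite[Theorem 7]{Us}, and \cite[Lemma 3.1]{OOT}.

\begin{lemma}\label{LEM:BD}
Let $H:E_N\to\R$ be continuous and of polynomial growth, and suppose that $H(u)+\|u\|_{L^2}^3$ is bounded from above on $E_N$. Then
\[
\log\E\big[e^{H(Y_N)}\big]=\sup_{\Theta\in\D_N}\E\big[H(Y_N+\Theta)-I(\Theta)\big].
\]
\end{lemma}

The restriction to $\D_N$ loses nothing. Projecting a drift onto $E_N$ lowers its cost, and a drift that fails the moment condition gives the value $-\infty$.

Given $\Ups\in\D_N$, we use the following notation in the rest of the paper:
\[
\Theta=\sigma\ZZ_N+\Ups,\quad u=Y_N+\Theta,\quad h=\|\Ups\|_{H^1_\omega},\quad a=\|\Ups\|_\A,\quad q=\|\Ups\|_{L^2}\|\Ups\|_{H^{s_0}} .
\]
We have $\frac12h^2\le I(\Ups)$, and $\|\Ups\|_{H^s}\le\omega^{s-1}h$ for $0\le s\le1$. Together with \eqref{int}, this gives
\begin{equation}\label{q}
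q\le\omega^{-\frac32+2\eps}h^2,\qquad q\les a^{\frac25}h^{\frac85}.
\end{equation}
For $L\le N$, write $\Theta_L=\pi_L\Theta$ and $\Ups_L=\pi_L\Ups$. Expanding the cube gives $V_L(u)=S_L+P_L$, where
\begin{equation}\label{SP}
S_L=\frac13\int\Y_L^3+\int\Y_L^2\Theta_L,\qquad P_L=\int Y_L\Theta_L^2+\frac13\int\Theta_L^3-m_L\int u_L .
\end{equation}
The last term accounts for the difference between the Wick orderings at masses $1$ and $\omega$.

\begin{lemma}\label{LEM:ren}
\textup{(i)} For all $L\le N$,
\begin{equation}\label{path}
|S_L|\les L^{2\eps}B^2(1+h),\qquad\bigg|P_L-\frac13\int\Ups_L^3\bigg|\les\omega B^3+B^2h+Bq .
\end{equation}
\textup{(ii)} If $H=\sigma V_N-G$ satisfies the hypotheses of Lemma \ref{LEM:BD}, then
\begin{equation}\label{var}
\log\int e^{\sigma V_N-\alpha_N^\omega-G}d\mu^\omega=\sup_{\Ups\in\D_N}\E\big[\sigma P_N-G(u)-I(\Ups)\big].
\end{equation}
\end{lemma}

\begin{proof}
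The bound on $S_L$ follows from $\|\Theta_L\|_{H^1}\les L^\eps B+h$. By \eqref{tri} and \eqref{emb}, both $\int Y_L\Theta_L^2$ and $\int(\pi_L\ZZ_N)\Ups_L^2$ are $O(B^3+B^2h+Bq)$. The other terms of $\int(\Theta_L^3-\Ups_L^3)$ are $O(B^3+B^2h)$ by H\"older's and Sobolev's inequalities. Lastly, $m_L|\int u_L|\les\omega(B+\omega^{-1}h)$. This proves (i).

The process $\Y_L^2(t)$ is a martingale and $\E\int\Y_L^3=0$. Hence
\begin{equation}\label{ito}
\E[S_L]=\E\int_0^1\jb{\dot\ZZ_L,\dot\Theta}_{H^1_\omega}dt .
\end{equation}
Taking $L=N$, completing the square, and using \eqref{ZZ}, we get $\E[\sigma S_N-I(\Theta)]=\alpha_N^\omega-\E[I(\Ups)]$. Since $\Ups\mapsto\sigma\ZZ_N+\Ups$ is a bijection of $\D_N$, part (ii) follows from Lemma \ref{LEM:BD}.
\end{proof}

\section{Construction of the $\Phi^3_3$-measure in the weakly nonlinear regime}

In Subsection \ref{SUB:bar} we construct $\bar\rho$ for all values of the parameters. In Subsection \ref{SUB:tail} we prove the sharp estimate that makes it a finite measure under \eqref{weak}.

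\subsection{The $\sigma$-finite measure and its singularity}\label{SUB:bar}

\begin{proposition}\label{PROP:bar}
Let $\sigma,A,\gamma>0$. There is a nonzero Borel measure $\bar\rho$ on $\A$ such that, for every $\delta>0$, the measures $\nu_{N,\delta}$ in \eqref{nu} converge weakly on $\A$ to the finite measure $\nu_\delta=e^{-\delta\|u\|_\A^{20}}\bar\rho$. The measures $\bar\rho$ and $\mu$ are mutually singular.
\end{proposition}

\begin{proof}
In this proof $\omega=1$, so that $m_L=0$. Constants may depend on $\delta$ and on the function $g$ below.

\smallskip\noindent
$\bullet$ \textbf{Step 1: Coercivity.}
Let $g:\A\times\R\to\R$ be bounded and Lipschitz. By \eqref{var},
\[
w_N:=\log\int e^{\sigma V_N-\alpha_N-\delta\|u_N\|_\A^{20}-g(u_N,X_N)}d\mu=\sup_{\Ups\in\D_N}\E[J_N(\Ups)],
\]
where
\[
J_N(\Ups)=\sigma P_N-\delta\|u\|_\A^{20}-g(u,X_N(u))-I(\Ups).
\]
We have $\|\Ups_L\|_{L^3}^3\les a^{6/5}h^{9/5}$ by \eqref{int}. Hence \eqref{path}, \eqref{q}, and Young's inequality give, for every $\eta>0$ and $L\le N$,
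\begin{equation}\label{Pc}
|P_L|\le\eta(h^2+a^{20})+C_\eta B^6 .
\end{equation}
Also, $\|u\|_\A^{20}\ge ca^{20}-CB^{20}$. Therefore
\begin{equation}\label{coer}
\E[J_N(\Ups)]\le C-c\,\E\big[a^{20}+I(\Ups)\big],\qquad\E[J_N(0)]\ge-C .
\end{equation}
In particular, $w_N$ is bounded.

\smallskip\noindent
$\bullet$ \textbf{Step 2: Convergence of $w_N$.}
Let $L\le N$, and choose $\Ups\in\D_L\subset\D_N$ with $\E[J_L(\Ups)]\ge w_L-L^{-1}$. By \eqref{coer}, $\E[a^{20}+h^2]\le C$. The expressions $J_N(\Ups)$ and $J_L(\Ups)$ differ only through the stochastic terms, since
\begin{equation}\label{Xexp}
X_N(u)=\int\Y_N^2-m_N+2\int Y_N\Theta+\int\Theta^2 .
\end{equation}
Taking differences term by term and using \eqref{tri} and \eqref{emb}, we obtain
\[
|J_N(\Ups)-J_L(\Ups)|\les d_{N,L}\big(\tilde B^{19}+a^{19}+\tilde Bh+q\big),\qquad\tilde B=B_N+B_L .
\]
By \eqref{q} and Lemma \ref{LEM:B}, the second factor is bounded in $L^{20/19}$, while $d_{N,L}\to0$ in $L^{20}$. Thus $w_N\ge w_L-o(1)$ as $L\to\infty$, uniformly in $N\ge L$. This gives $\liminf w_N\ge\limsup w_L$, so $w_N$ converges.

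\smallskip\noindent
$\bullet$ \textbf{Step 3: The limit.}
The function $e^{-A|x|^\gamma}$ is a uniform limit of functions $e^{-g_0(x)}$ with $g_0$ bounded and Lipschitz. So Steps 1 and 2 show that $\int f\,d\nu_{N,\delta}$ converges for every bounded Lipschitz $f$ on $\A$ with $\inf f>0$, and hence for every bounded Lipschitz $f$.

Adding $\|u\|_*\les B+h$ to $J_N$ does not affect the upper bound in \eqref{coer}. Hence $\int e^{\|u\|_*}d\nu_{N,\delta}$ is bounded, and $\{\nu_{N,\delta}\}$ is tight on $\A$. It follows that $\nu_{N,\delta}$ converges weakly to a finite measure $\nu_\delta$. The choice $\Ups=0$ in \eqref{var}, for which $|X_N(u)|\les B^2$, shows that $\inf_NZ_{N,\delta}>0$. Thus $\nu_\delta\ne0$.

For $\delta>\delta'>0$, the identity $\nu_{N,\delta}=e^{-(\delta-\delta')\|u\|_\A^{20}}\nu_{N,\delta'}$ passes to the limit. Hence $\bar\rho:=e^{\delta\|u\|_\A^{20}}\nu_\delta$ does not depend on $\delta$.

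\smallskip\noindent
$\bullet$ \textbf{Step 4: Singularity.}
Let $\theta_L=(\log L)^{-3/4}$. Since $\|V_L\|_{L^2(\mu)}^2\les\log L$, we have $\theta_LV_L\to0$ in $L^2(\mu)$. On the other hand, for $N\ge L$, \eqref{ito}, \eqref{ZZ}, and Cauchy's inequality give
\[
\sigma\E[S_L]=2\alpha_L+\sigma\E\int_0^1\jb{\dot\ZZ_L,\dot\Ups}_{H^1}dt\ge\alpha_L-\E[I(\Ups)].
\]
Drop the factor $e^{-A|X_N|^\gamma}\le1$, and apply \eqref{var}, \eqref{Pc}, and \eqref{coer} with $g=0$. For large $L$ and all $N\ge L$, we get
\[
\log\int e^{-\theta_L\sigma V_L}d\nu_{N,\delta}\le\sup_{\Ups\in\D_N}\E\big[J_N(\Ups)-\theta_L\sigma(S_L+P_L)\big]\le C-\theta_L\alpha_L .
\]
The integrand is continuous and nonnegative on $\A$, so the same bound holds for $\nu_\delta$. Now $\theta_L\alpha_L\to\infty$. Along a subsequence, therefore, $\theta_LV_L\to\infty$ $\bar\rho$-almost everywhere and $\theta_LV_L\to0$ $\mu$-almost everywhere.
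\end{proof}

\subsection{Uniform exponential integrability and tightness}\label{SUB:tail}

We measure the size of the soliton contained in $u$ by
\begin{equation}\label{T}
T_N(u)=\max_{1\le L\le N}\big(V_L(u)-L^{\frac16}\big)_++\|u_N\|_* .
\end{equation}
The term $L^{1/6}$ absorbs the Gaussian fluctuations of $V_L$ at all scales. It is small enough not to disturb the size of a soliton to the accuracy that we need. The next proposition is the main estimate of the paper.

\begin{proposition}\label{PROP:key}
Let $\sigma>0$. For $\omega\ge1$, set $\ell=2M\omega^3/(3\sigma^3)$. Then, for all large $\omega$ and all $N$,
\[
\int\ind_{\{\ell\le T_N\le\ell+1\}}e^{\sigma V_N-\alpha_N}d\mu^\omega\le\exp\bigg(-\frac M{3\sigma^2}\omega^3+C\omega^{\frac74}\bigg).
\]
\end{proposition}

The proof rests on two pathwise lemmas, which we prove at the end of the subsection. In the notation of Lemma \ref{LEM:ren}, put
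\[
T=T_N(u),\qquad\tau=\max_{1\le L\le N}\frac13\|\Ups_L\|_{L^3}^3,\qquad\mathcal E=\omega B^3+B^3h^{\frac98}+Bq .
\]

\begin{lemma}\label{LEM:T}
We have $P_N\le T+C\mathcal E$ and $T\le\tau+C\mathcal E$.
\end{lemma}

\begin{lemma}\label{LEM:E}
For every $C_0>0$, there is $C>0$ such that
\[
C_0\mathcal E\le C\omega^{-\frac54}h^2+(T-\ell)^4+C\omega^{\frac74}B^{60}.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{PROP:key}]
Let
\[
G=\tfrac32\sigma|T_N-\ell|+(T_N-\ell)^4 .
\]
This function is bounded by a constant on $\{\ell\le T_N\le\ell+1\}$. Since $T_N\ge\|u_N\|_*$, the function $\sigma V_N-G$ satisfies the hypotheses of Lemma \ref{LEM:BD}. Also, $\alpha_N^\omega\le\alpha_N$ and $\frac12\sigma\ell=M\omega^3/(3\sigma^2)$. By \eqref{var} and Lemma \ref{LEM:B}, it is therefore enough to prove the pathwise bound
\begin{equation}\label{goal}
J:=\sigma P_N-G(u)-\tfrac12h^2\le-\tfrac12\sigma\ell+C\omega^{\frac74}B^{60}.
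\end{equation}

Our choice of $\ell$ means that $(2M)^{1/3}\omega=\sigma(3\ell)^{1/3}$. Applying Lemma \ref{LEM:sob} to each $\Ups_L$, we obtain
\begin{equation}\label{sob}
\tfrac12(1+C\omega^{-2})h^2\ge\tfrac32\sigma\ell^{\frac13}\tau^{\frac23}\ge\tfrac32\sigma\min(\ell,\tau).
\end{equation}
We also have the elementary inequality
\[
\sigma T-\tfrac32\sigma|T-\ell|-\tfrac32\sigma\min(\ell,T)=\sigma T-\tfrac32\sigma\max(\ell,T)\le-\tfrac12\sigma\ell .
\]
By Lemma \ref{LEM:T}, $P_N\le T+C\mathcal E$ and $\min(\ell,T)\le\min(\ell,\tau)+C\mathcal E$. Using these bounds and then Lemma \ref{LEM:E}, we get
\begin{align*}
J&\le-\tfrac12\sigma\ell+\tfrac32\sigma\min(\ell,\tau)-\tfrac12h^2+C\mathcal E-(T-\ell)^4\\
&\le-\tfrac12\sigma\ell+\Big[\tfrac32\sigma\min(\ell,\tau)-\tfrac12(1-C\omega^{-\frac54})h^2\Big]+C\omega^{\frac74}B^{60}.
\end{align*}
For large $\omega$, \eqref{sob} shows that the bracket is at most $C\omega^{-5/4}\ell\les\omega^{7/4}$. This proves \eqref{goal}.
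\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:main}\,(i)]
For $\gamma\ge3$, let
\[
F^*(\lambda)=\sup_{x\in\R}\big(\tfrac\lambda2x-A|x|^\gamma\big).
\]
If $\gamma=3$, then $F^*(\lambda)=\lambda^{3/2}/(3\sqrt{6A})\le\omega^3/(3\sqrt{6A})$. If $\gamma>3$, then $F^*(\lambda)=C\lambda^{\gamma/(\gamma-1)}=o(\omega^3)$.

Given a large $\ell$, choose $\omega$ as in Proposition \ref{PROP:key}. We have $-A|X_N|^\gamma\le F^*(\lambda)-\frac\lambda2X_N$. Combining this with \eqref{mass}, Lemma \ref{LEM:mass}, and Proposition \ref{PROP:key}, we obtain
\begin{equation}\label{level}
\log\int\ind_{\{\ell\le T_N\le\ell+1\}}e^{-R_N}d\mu\le F^*(\lambda)+\bigg(\frac{2\pi^2}3-\frac M{3\sigma^2}\bigg)\omega^3-\frac\kappa2\omega^2+C\omega^{\frac74}
\end{equation}
for all $N$. For $\gamma=3$, this gives \eqref{expo}. Under \eqref{weak}, including the case $\gamma=3$ and $\sigma=\sigma_*(A)$, the right-hand side of \eqref{level} is at most $-\frac\kappa4\omega^2$ for large $\omega$. Summing over the levels $\ell=r,r+1,\dots$, we find $r_0$ such that
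\begin{equation}\label{tail}
\sup_N\int\ind_{\{T_N\ge r\}}e^{-R_N}d\mu\le Ce^{-cr^{2/3}}\qquad(r\ge r_0).
\end{equation}
On $\{T_N\le r_0\}$ we have $\|u_N\|_\A\les r_0$. This set thus contributes at most $CZ_{N,1}$ to $Z_N$, which is bounded by Proposition \ref{PROP:bar}.

Recall that $T_N\ge\|u_N\|_*$ and that $\eps>0$ can be taken arbitrarily small. By \eqref{tail}, the measures $(\pi_N)_\#(e^{-R_N}\mu)$ have bounded mass and are tight on $\C^{-\frac12-\eps}$ for every $\eps>0$. Any limit point $\tilde\rho$ satisfies $e^{-\|u\|_\A^{20}}\tilde\rho=\nu_1$, and so equals $\bar\rho$. Hence $Z_N\to\bar\rho(\A)\in(0,\infty)$ and $(\pi_N)_\#\rho_N\to\rho$.

The law of $u-u_N$ under $\rho_N$ is the same as under $\mu$. Thus $u-u_N\to0$ in probability in $\C^{-\frac12-\eps}$, and $\rho_N\to\rho$. The singularity was proved in Proposition \ref{PROP:bar}.
\end{proof}

It remains to prove the two lemmas.

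\begin{proof}[Proof of Lemma \ref{LEM:T}]
Since $B,\omega\ge1$, the second error term in \eqref{path} is $O(\mathcal E)$. So is $\|u\|_*\les B+h$.

We have $(1-12\eps)^{-1}\le\frac98$. By \eqref{path} and Young's inequality, for every $L\le N$,
\[
|S_L|\le L^{\frac16}+C\big(B^2(1+h)\big)^{\frac98}\le L^{\frac16}+C\mathcal E .
\]
Thus $V_L(u)-L^{1/6}\le\tau+C\mathcal E$ for every $L\le N$, which gives $T\le\tau+C\mathcal E$.

For the other inequality, take $L=\min(N,\lceil1+h^6\rceil)$. This choice is random, which is allowed because \eqref{path} holds for all $L$ simultaneously. Then
\[
L^{\frac16}+|S_L|\les B^2(1+h)^{1+12\eps}\les\mathcal E .
\]
If $L=N$, then $\Ups_L=\Ups$. Otherwise, Sobolev's inequality gives
\[
\bigg|\int(\Ups^3-\Ups_L^3)\bigg|\les\|\Ups-\Ups_L\|_{H^{\frac12}}h^2\les L^{-\frac12}h^3\le1 .
\]
In both cases,
\[
T\ge V_L(u)-L^{\frac16}\ge\frac13\int\Ups^3-C\mathcal E\ge P_N-C\mathcal E .\qedhere
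\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{LEM:E}]
The term $\omega B^3$ is at most $\omega^{7/4}B^{60}$. By Young's inequality,
\[
B^3h^{\frac98}\le\omega^{-\frac54}h^2+\omega^{\frac{45}{28}}B^{\frac{48}7},
\]
and $\frac{45}{28}<\frac74$. We are left with $Bq$.

If $B\le\omega^{1/5}$, the first bound in \eqref{q} gives $Bq\le\omega^{-5/4}h^2$.

Suppose that $B>\omega^{1/5}$. Then $\ell\les B^{15}$, and so
\[
a\les\|u\|_*+B\le T+B\les|T-\ell|+B^{15}.
\]
By the second bound in \eqref{q} and Young's inequality,
\begin{align*}
C_0Bq&\le\omega^{-\frac54}h^2+C\omega^5B^5a^2\\
&\le\omega^{-\frac54}h^2+CB^{30}\big((T-\ell)^2+B^{30}\big)
\le\omega^{-\frac54}h^2+(T-\ell)^4+CB^{60}.\qedhere
\end{align*}
\end{proof}

\section{Non-normalizability in the strongly nonlinear regime}

\subsection{Divergence of the partition function}

Part (ii) of Theorem \ref{THM:main} follows from a lower bound that matches \eqref{level} at leading order. We set $Z_{N,0}=Z_N$.

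\begin{proposition}\label{PROP:low}
Let $b\ge1$. There is $C=C(b)$ with the following property. Let $1\le\omega\le N$, $0\le x\le b\omega$, and $\zeta=1+\omega^2/N$. Let $\delta>0$, or let $\delta=0$ and $\gamma=3$. Then
\begin{equation}\label{low}
\log Z_{N,\delta}\ge\frac{\sigma^4}{6M^2}(2\pi^2\omega+x)^3-\frac{\pi^2}3\omega^3-A(x+C\zeta)^\gamma-C\omega^2\zeta-C\delta\omega^{10}.
\end{equation}
\end{proposition}

\begin{proof}
Define $\beta\sim\omega$ by $M\beta/\sigma^2=2\pi^2\omega+x$. Fix $\chi\in C_c^\infty((-\pi,\pi)^3)$ equal to $1$ near the origin, and set
\[
\Phi(y)=\sigma^{-1}\beta^2\chi(y)Q(\beta y),\qquad\phi=\pi_N\Phi .
\]
By \eqref{poh} and the decay of $Q$,
\[
\|\Phi\|_{L^2}^2=\frac{M\beta}{\sigma^2}+O(1),\qquad\|\nabla\Phi\|_{L^2}^2=\frac{M\beta^3}{\sigma^2}+O(1),\qquad\int\Phi^3=\frac{2M\beta^3}{\sigma^3}+O(1).
\]
We also have $\|\Phi\|_{H^s}\les\omega^{s+1/2}$ for $0\le s\le2$, and $\|\Phi\|_{H^{-1/2}}\les\|\Phi\|_{L^{3/2}}\les1$. Hence
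\[
\|\Phi-\phi\|_{L^2}^2\les\frac{\omega^3}{N^2}\le\zeta,\qquad\bigg|\int(\Phi^3-\phi^3)\bigg|\les N^{-1}\|\Phi\|_{H^{\frac32}}\|\Phi\|_{H^{\frac12}}^2\les\omega^2\zeta .
\]

We use \eqref{mass}, and then \eqref{var} with the drift $\Ups(t)=t\phi$. Since $\alpha_N-\alpha_N^\omega\les\omega$, we obtain
\begin{equation}\label{trial}
\begin{split}
\log Z_{N,\delta}\ge{}&D_N-\tfrac12\|\phi\|_{H^1_\omega}^2-C\omega\\
&+\E\Big[\sigma P_N+\tfrac\lambda2X_N(u)-A|X_N(u)|^\gamma-\delta\|u\|_\A^{20}\Big].
\end{split}
\end{equation}
Here $h^2\les\omega^3$, and $q\les\omega^2$ by \eqref{q}. So \eqref{path} gives
\[
\E[\sigma P_N]-\tfrac12\|\phi\|_{H^1_\omega}^2\ge\frac{M\beta^3}{6\sigma^2}-\frac{\omega^2}2(2\pi^2\omega+x)-C\omega^2\zeta .
\]

Next, consider \eqref{Xexp} with $\Theta=\sigma\ZZ_N+\phi$. The term $\int Y_N\phi$ is a centered Gaussian variable of variance at most $\|\phi\|_{H^{-1}}^2\les1$. The term $\int\Y_N^2$ and all the terms involving $\ZZ_N$ are $O(B^2)$. By Lemma \ref{LEM:mass}, $\|\phi\|_{L^2}^2-m_N=x+O(\zeta)$. Hence $\E|X_N(u)-x|^p\les_p\zeta^p$ for every finite $p\ge1$. It follows that
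\[
\E\big[\tfrac\lambda2X_N(u)\big]\ge\tfrac12\omega^2x-C\omega^2\zeta,\qquad\E|X_N(u)|^\gamma\le(x+C\zeta)^\gamma .
\]
Finally, $\|u\|_\A\les B+\omega^{1/2}$, and $D_N\ge\frac{2\pi^2}3\omega^3-C\omega^2\zeta$ by Lemma \ref{LEM:mass}. Inserting these bounds into \eqref{trial} gives \eqref{low}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:main}\,(ii)]
Take $\delta=\omega^{-10}$ and let $N\to\infty$ in \eqref{low}, so that $\zeta\to1$. By Proposition \ref{PROP:bar}, both $\log\bar\rho(\A)$ and $\liminf_N\log Z_N$ are at least
\[
\Psi(\omega,x)=\frac{\sigma^4}{6M^2}(2\pi^2\omega+x)^3-\frac{\pi^2}3\omega^3-A(x+C)^\gamma-C\omega^2 ,
\]
for $0\le x\le b\omega$ and with $C=C(b)$. We show that $\Psi$ is unbounded from above in each of the three cases in which \eqref{weak} fails.

\smallskip\noindent
$\bullet$ \textbf{Case 1: $\gamma<3$.}
Choose $b$ with $\sigma^4b^3/(6M^2)>\pi^2/3$, and take $x=b\omega$. Then $\Psi\to\infty$ as $\omega\to\infty$.

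\smallskip\noindent
$\bullet$ \textbf{Case 2: $\gamma=3$ and $\sigma>\sigma_*(A)$.}
Take $x=\omega/\sqrt{6A}$. By \eqref{thr},
\begin{equation}\label{gain}
\frac{\sigma^4}{6M^2}(2\pi^2\omega+x)^3-\frac{\pi^2}3\omega^3-Ax^3=c_*\omega^3,\qquad
c_*=\frac{M}{6\sigma_*(A)^2}\bigg(\frac{\sigma^4}{\sigma_*(A)^4}-1\bigg)>0 .
\end{equation}
The remaining terms of $\Psi$ are $O(\omega^2)$.

\smallskip\noindent
$\bullet$ \textbf{Case 3: $\gamma>3$ and $\sigma\ge\sigma_\infty$.}
Now $\sigma^4/(6M^2)\ge1/(24\pi^4)$, and so
\[
\Psi(\omega,x)\ge\big(\tfrac12x-C\big)\omega^2-A(x+C)^\gamma .
\]
Take $b=1$, fix $x>2C$, and let $\omega\to\infty$.

\smallskip
Thus $\bar\rho(\A)=\infty$ and $Z_N\to\infty$. For $\gamma>\frac32$,
\[
\rho_N(\|u_N\|_\A\le r)\le e^{r^{20}}Z_{N,1}/Z_N\longrightarrow0 .
\]
Since $u-u_N\to0$ in probability in $\A$, the same holds with $u$ in place of $u_N$. A weak limit along a subsequence would then give zero mass to every open ball, which is impossible.
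\end{proof}

\subsection{Collapse of the truncated $\Phi^3_3$-measures}

In this subsection, $\gamma=3$, $\sigma>\sigma_*(A)$, and $N$ is large. For $A'\ge A$, set
\[
\Gamma(A')=\log\int e^{\sigma V_N-A'|X_N|^3}d\mu ,
\]
so that $\Gamma(A)=\log Z_N+\alpha_N$.

Apply \eqref{low} with $\delta=0$, $x=\omega/\sqrt{6A}$, and $\omega=\eta N$. By \eqref{gain}, $\log Z_N\ge(c_*-C\eta)\omega^3-C\omega^2$. Fixing a small $\eta>0$, we get
\begin{equation}\label{N3}
\Gamma(A)\ge\log Z_N\ge c_0N^3
\end{equation}
for some $c_0>0$. On the other hand, $\|u_N\|_{L^\infty}\les N^{3/2}\|u_N\|_{L^2}$ and $\|u_N\|_{L^2}^2=X_N+v_N$. Hence
\[
\sigma V_N\le CN^{\frac32}(|X_N|+N)^{\frac32}\le\tfrac A2|X_N|^3+CN^3 .
\]
This gives $\log Z_N\le CN^3$, which completes the proof of the first assertion of Theorem \ref{THM:main}\,(iii). Together with \eqref{N3}, it also gives $\int e^{A|X_N|^3/2}d\rho_N\le e^{CN^3}$. By Markov's inequality,
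\begin{equation}\label{mom}
\int|X_N|^p\,d\rho_N\les_pN^p\qquad(1\le p<\infty).
\end{equation}

The next lemma says that the taming acts as a positive squared mass of order $N^2$.

\begin{lemma}\label{LEM:X}
There is $c_1>0$ such that $\rho_N(X_N\le c_1N)\le e^{-cN^3}$ for all large $N$.
\end{lemma}

We first finish the proof of the theorem.

\begin{proof}[Proof of Theorem \ref{THM:main}\,(iii)]
Let $e$ be an element of the real orthonormal Fourier basis of $E_N$, with frequency $n$, so that $\|e\|_{L^\infty}\le\sqrt2$. Put $\xi=\int ue$. Under $\rho_N$, the law of $u_N$ has a density on $E_N$ proportional to
\[
\exp\big(-\tfrac12\|u_N\|_{H^1}^2+\sigma V_N-A|X_N|^3\big).
\]
Integration by parts in $\xi$ gives
\[
\E_{\rho_N}\Big[\big(\jb n^2+6A|X_N|X_N\big)\xi^2\Big]=1+\sigma\E_{\rho_N}\bigg[\xi\int(u_N^2-v_N)e\bigg].
\]
Let $y=N(\E_{\rho_N}\xi^2)^{1/2}$. The inner integral is $O(|X_N|+N)$. By \eqref{mom}, the right-hand side is therefore at most $1+Cy$.

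We have $\xi^2\le|X_N|+v_N$. By Cauchy--Schwarz, \eqref{mom}, and Lemma \ref{LEM:X},
\[
\E_{\rho_N}\big[(X_N^2+N^2)\xi^2\ind_{\{X_N\le c_1N\}}\big]=o(1).
\]
Hence the left-hand side is at least $6Ac_1^2y^2-o(1)$. It follows that $y\les1$, that is, $\E_{\rho_N}\xi^2\les N^{-2}$, uniformly in $n\in\Lambda_N$. The modes outside $\Lambda_N$ have the same law as under $\mu$. For $\frac12<s<\frac32$, we conclude that
\[
\int\|u\|_{H^{-s}}^2d\rho_N\les N^{-2}\sum_{n\in\Lambda_N}\jb n^{-2s}+\sum_{n\notin\Lambda_N}\jb n^{-2-2s}\les N^{1-2s}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{LEM:X}]
$\bullet$ \textbf{Step 1: Small values of $|X_N|$.}
We show that a larger taming coefficient lowers $\Gamma$ by an amount of order $N^3$. The idea is to dilate the drift, which multiplies the gain cubically and the cost only quadratically.

Work with $\omega=1$. Let $0<\eta<1$ and $r=1+\eta$. For $\Theta\in\D_N$, put
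\[
u=Y_N+\Theta,\qquad u'=Y_N+r\Theta,\qquad U=\|Y_N\|_{L^2}^2+\|\Theta\|_{L^2}^2 .
\]
Since $\|Y_N\|_{L^2}^2\le B+v_N$ and $\|u\|_{L^2}^2=X_N(u)+v_N$, we have
\[
U\les|X_N(u)|+N+B,\qquad|X_N(u')-X_N(u)|\les\eta U .
\]
Moreover, $\|Y_N\|_{L^\infty}+\|\Y_N^2\|_{L^2}+|\int\Y_N^3|\les N^{1+\eps}B$. The terms cubic in $\Theta$ cancel in $V_N(u')-r^3V_N(u)$. By \eqref{SP} and Young's inequality,
\[
|V_N(u')-r^3V_N(u)|\les N^{1+\eps}B(1+U)\le\eta^3U^3+C_\eta N^2B^2 .
\]
Consequently, there are $A'>A$ and $C>0$, both independent of $\eta$, such that
\[
\sigma V_N(u')-A|X_N(u')|^3\ge r^3\sigma V_N(u)-A'|X_N(u)|^3-C\eta^3(N+B)^3-C_\eta N^2B^2 .
\]
Subtract $I(r\Theta)\le r^3I(\Theta)$, use $A'\le r^3A'$, take expectations, and take the supremum over $\Theta$. Lemma \ref{LEM:BD} gives
\[
\Gamma(A)\ge r^3\Gamma(A')-C\eta^3N^3-C_\eta N^2 .
\]
Since $1-r^{-3}\ge\eta/2$, it follows from \eqref{N3} that
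\[
\Gamma(A)-\Gamma(A')\ge\tfrac12c_0\eta N^3-C\eta^3N^3-C_\eta N^2\ge c_2N^3
\]
for a small fixed $\eta$, some $c_2>0$, and all large $N$. Choose $c_1>0$ with $(A'-A)c_1^3=c_2/2$. Then
\[
\rho_N(|X_N|\le c_1N)\le e^{(A'-A)c_1^3N^3+\Gamma(A')-\Gamma(A)}\le e^{-c_2N^3/2}.
\]

\smallskip\noindent
$\bullet$ \textbf{Step 2: Negative values of $X_N$.}
Write $u_N=z+w$, where $z\in\R$ and $\int w=0$, and let $X'=\|w\|_{L^2}^2-v_N$. Then
\[
X_N=z^2+X',\qquad V_N=\frac13z^3+zX'+\frac13\int w^3 .
\]
Given $w$, the conditional density of $z$ under $\rho_N$ is proportional to $e^{\psi(z)}$, where
\[
\psi(z)=-\tfrac12z^2+\tfrac\sigma3z^3+\sigma zX'-A|z^2+X'|^3 .
\]
The event $\{X_N\le-c_1N\}$ can occur only if $-v_N\le X'<0$. On this event, $|z|\les N^{1/2}$ and $\psi(z)\le CN^{3/2}-Ac_1^3N^3$. On the interval $|z-\sqrt{-X'}|\le1$, we have $|z^2+X'|\les N^{1/2}$, and so $\psi(z)\ge-CN^{3/2}$. The conditional probability of the event is thus at most
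\[
CN^{\frac12}\exp\big(CN^{\frac32}-Ac_1^3N^3\big),
\]
uniformly in $w$. Together with Step 1, this proves the lemma.
\end{proof}

\end{document}
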